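\documentclass{amsart}
\usepackage{amssymb,amsmath,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\K}{\mathcal{K}_\Lambda}
\newcommand{\A}{\mathcal{A}_\Lambda}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}

\begin{document}

\title[Uniqueness and nonuniqueness with measure data]{Uniqueness and nonuniqueness for degenerate parabolic equations involving measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

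\begin{abstract}
We consider degenerate parabolic equations of $p$-Laplace type with measurable coefficients in dimension $n\ge2$, and ask whether a solution obtained by approximating a measure depends on the approximation. For every $p>4$ it can. We construct an operator, homogeneous in the gradient and smooth away from one point, for which a single Dirac mass produces a continuum of solutions. For $2<p\le4$ we prove uniqueness for every operator and every purely atomic signed measure. The same threshold decides whether nonnegative solutions of equal mass approach each other in $L^1$ for large times.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy--Dirichlet problem
\begin{equation}\label{pde}
\left\{\begin{alignedat}{2}
u_t-\ddiv\ba(Du,x,t)&=\mu&&\quad\text{in }\Omega_T,\\
u&=0&&\quad\text{on }\partial_p\Omega_T.
\end{alignedat}\right.
\end{equation}
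Here $\Omega\subset\R^n$, $n\ge2$, is a bounded domain, $\Omega_T=\Omega\times(0,T)$ has parabolic boundary $\partial_p\Omega_T$, and $\mu$ is a finite signed Radon measure on $\Omega_T$. The operator $\ba$ is measurable in $(x,t)\in\R^{n+1}$, of class $C^1$ in $\xi$, and satisfies
\begin{equation}\label{str}
\left\{\begin{aligned}
&|\ba(\xi,x,t)|+|\xi||D_\xi\ba(\xi,x,t)|\le\La_1|\xi|^{p-1},\\
&D_\xi\ba(\xi,x,t)\zeta\cdot\zeta\ge\La_0|\xi|^{p-2}|\zeta|^2
\end{aligned}\right.
\end{equation}
with $\La_1\ge\La_0>0$. The model is $\ba=|\xi|^{p-2}\xi$. We work in the degenerate range $p>2$. Writing $F=\ba(\xi_1,x,t)-\ba(\xi_2,x,t)$ and $G=|\xi_1|+|\xi_2|$, we have from \eqref{str}
\begin{equation}\label{mon}
F\cdot(\xi_1-\xi_2)\ge c^{-1}G^{p-2}|\xi_1-\xi_2|^2,\qquad |F|\le c\,G^{p-2}|\xi_1-\xi_2|.
\end{equation}

Boccardo and Gallou\"et \cite{BG} solved \eqref{pde} by smoothing $\mu$ and passing to the limit; see also \cite{BDGO}. Such a limit is called a SOLA. Its gradient obeys pointwise potential estimates \cite{KM} and, under assumptions on the coefficients and the boundary, the global Calder\'on--Zygmund estimates of Byun, Park and Shin \cite{BPS}. Uniqueness is known for integrable data \cite{Dal} and, for renormalized solutions, for measures that do not charge sets of zero capacity \cite{DPP}. For general measures it is recorded as open in \cite[Section 2.2]{BPS}; see \cite{DMOP,Kil} for the elliptic question. Even the Dirac mass has resisted. Kamin and V\'azquez \cite{KV} proved that the fundamental solution of the model equation is unique. For general operators it satisfies sharp Barenblatt type bounds \cite{BRVV}, but its uniqueness is listed as unknown in \cite[Section 4]{DMV}.

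Our goal is to settle the question for the Dirac mass in the whole degenerate range. The fundamental solution is unique for all operators satisfying \eqref{str} if and only if $p\le4$ (Theorems \ref{T1} and \ref{T2}). In particular, SOLA are not unique in general. Unlike Serrin's pathological solutions \cite{Ser}, the solutions we construct are limits of ordinary weak solutions with nonnegative bounded data. They exist in every dimension $n\ge2$, including $p>n$, where the elliptic problem is well posed for every measure. Moreover, the operator is homogeneous in $\xi$. In the elliptic theory homogeneity gives uniqueness of fundamental solutions, since multiples of solutions can be compared; see \cite{KiV} and the recent paper \cite{Car}.

Let us describe the methods. The difference of two solutions diffuses with conductivity comparable to $|Du|^{p-2}$, and nonuniqueness requires a barrier between its positive and negative parts. Along a meandering strip of length $L$ and width $1/L$, the function $u$ can change by a unit amount with $|Du|\approx1/L$. The conductance across the strip is then $L^{4-p}$. For $p>4$, iteration gives barriers of arbitrarily small conductance with fixed ellipticity constants. We arrange them around a Barenblatt solution. Homogeneity is overcome by travelling waves at the parabolic scale, which have no elliptic counterpart. For $p\le4$, a Jacobian estimate shows that $u$ cannot vary along a barrier, while conservation of mass shows that a barrier cannot move inside the support of $u$. These two facts are incompatible with spreading from a point.

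The meander is inspired by Whitney's function \cite{Whi}. Laminates and localized plane waves come from homogenization and convex integration \cite{Tar,MS}, and the logarithmic test function from Moser \cite{Mos}. That homogenization need not preserve monotonicity of the form \eqref{mon} is pointed out by Clozeau and Gloria \cite{CG}.

The paper is organized as follows. Section \ref{S2} contains the main results and the standard tools. In Section \ref{S3} we build the microstructures, and in Section \ref{S4} we use them to produce two solutions that never merge. Section \ref{S5} proves the decay estimate for $p\le4$. The main theorems are deduced in Section \ref{S6}.

\section{Preliminaries and main results}\label{S2}

\subsection{Notation}
The operators $D$ and $\ddiv$ act in the space variables, $\|\cdot\|_q$ is the $L^q$ norm, and $\mathbf 1_U$ is the characteristic function of $U$. We write $f_\pm=\max\{\pm f,0\}$ and
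\[
p'=\frac p{p-1},\qquad\theta=\frac1{n(p-2)+p}.
\]
The letter $c$ denotes positive constants that may change from line to line. The \emph{Cauchy problem} means $u_t=\ddiv\ba(Du,x,t)$ in $\R^n$ with prescribed initial values. The scaling
\begin{equation}\label{scal}
u(x,t)\mapsto\tau^{n\theta}u(\tau^\theta x,\tau t)
\end{equation}
preserves the mass $\int u\,dx$ and the class of equations satisfying \eqref{str}.

\subsection{SOLA}
We use the definition in \cite{BPS}.

\begin{definition}\label{sola}
A function $u$ is a \emph{SOLA} of \eqref{pde} if it is the limit in $L^{p-1}(0,T;W^{1,p-1}_0(\Omega))$ of weak solutions $u_m\in C([0,T];L^2(\Omega))\cap L^p(0,T;W_0^{1,p}(\Omega))$ of \eqref{pde} with data $\mu_m\in L^\infty(\Omega_T)$, where $\mu_m\rightharpoonup\mu$ as measures and
\begin{equation}\label{tv}
\limsup_{m\to\infty}|\mu_m|(Q)\le|\mu|(Q\cup\partial_pQ)
\end{equation}
for every cylinder $Q=B\times(t_1,t_2)\subset\R^{n+1}$. All measures are extended by zero.
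\end{definition}

If $\{\mu_m\}$ is bounded in $L^1$, then by \cite{BG,BDGO}
\begin{equation}\label{cpt}
\{u_m\}\text{ is relatively compact in }L^q(0,T;W^{1,q}_0(\Omega)),\quad 1\le q<p-\tfrac n{n+1}.
\end{equation}

\subsection{Main results}

\begin{theorem}\label{T1}
Let $p>4$, $n\ge2$ and $(x_0,t_0)\in\Omega_T$. There is an operator $\ba$ satisfying \eqref{str}, with $\La_0,\La_1$ depending only on $n$ and $p$, such that
\begin{enumerate}
\item $\ba(s\xi,x,t)=|s|^{p-2}s\,\ba(\xi,x,t)$ for all $s\in\R$;
\item $\ba$ is of class $C^\infty$ where $\xi\ne0$ and $(x,t)\ne(x_0,t_0)$;
\item problem \eqref{pde} with $\mu=\delta_{(x_0,t_0)}$ has a continuum of nonnegative SOLA.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T2}
Let $2<p\le4$, $n\ge2$, and let $\ba$ satisfy \eqref{str}. If $\mu=\sum_ic_i\delta_{(x_i,t_i)}$ with $c_i\in\R$ and $\sum_i|c_i|<\infty$, then \eqref{pde} has exactly one SOLA.
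\end{theorem}

The next theorem concerns ordinary solutions with integrable initial data.

\begin{theorem}\label{T3}
Let $n\ge2$ and $p>2$. The following are equivalent.
\begin{enumerate}
\item $p\le4$.
\item For every $\ba$ satisfying \eqref{str}, any two solutions $u,v$ of the Cauchy problem with nonnegative initial data in $L^1(\R^n)$ of equal mass satisfy $\|u(t)-v(t)\|_1\to0$ as $t\to\infty$.
\end{enumerate}
For $p>4$, assertion (2) fails for a homogeneous operator that is smooth in $(x,t)\in\R^n\times[0,\infty)$ and for Lipschitz data with compact support.
\end{theorem}

\begin{remark}
Two questions are not settled here. For $2<p\le4$ we do not treat nonatomic singular measures. For $p>4$ our operator oscillates strongly near the pole, so Theorem \ref{T1} says nothing about the model equation or about the small BMO coefficients of \cite{BPS}.
\end{remark}

\subsection{Preliminary tools}
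Weak solutions of the Dirichlet or Cauchy problem satisfy the $L^1$-contraction inequality
\begin{equation}\label{contr}
\|(u-v)_+(t)\|_1\le\|(u-v)_+(s)\|_1+\int_s^t\!\!\int(\mu_u-\mu_v)_+\,dx\,d\tau,\qquad s<t,
\end{equation}
where $\mu_u,\mu_v$ are their right-hand sides. Solutions with $L^1$ data are defined from it by density. Suppose next that $\tilde u_t-\ddiv\tilde E=\mu_u$, and that $\tilde u$ has the same lateral values as $u$ and agrees with $u$ at time $s$. Testing with $u-\tilde u$ and using \eqref{mon} and Young's inequality gives
\begin{equation}\label{en}
\|(u-\tilde u)(t)\|_2^2\le c\int_s^t\!\!\int|\ba(D\tilde u,x,\tau)-\tilde E|^{p'}dx\,d\tau.
\end{equation}

\begin{lemma}\label{basic}
Let $u$ solve the Cauchy problem with bounded, compactly supported datum $u_0$, and let $M_0=\|u_0\|_1$. Then $\int u(t)\,dx$ is constant, and the following hold with constants depending only on $n,p,\La_0,\La_1$.
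\begin{enumerate}
\item $\|u(t)\|_\infty\le cM_0^{p\theta}t^{-n\theta}$.
\item $\supp u(t)$ lies within distance $c(M_0^{p-2}t)^\theta$ of $\supp u_0$.
\item For $t>0$, $u$ satisfies local H\"older estimates in terms of its supremum.
\item If $u\ge0$ and $b=\fint_{B_R(x_0)}u(s)\,dx>0$, then $u\ge b/c$ in $B_{4R}(x_0)\times(s+\tau/2,s+\tau)$, where $\tau=c_1R^pb^{2-p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the standard smoothing estimate, see \cite{BRVV}. Part (3) is in \cite[Chapter III]{DiB}, and (4) is \cite[Theorem 1.1]{Kuu}. For (2) we use De Giorgi's lemma with initial data \cite[Chapter 3, Lemma 4.1]{DGV}. It says that if $u\le M$ in $B_{2\rho}\times(s,s+\tau)$, $u(s)=0$ in $B_{2\rho}$ and $\rho^p\ge cM^{p-2}\tau$, then $u\le M/2$ in $B_\rho\times(s,s+\tau)$. Iterate with $M/2,M/4,\dots$, and do the same for $-u$. The support then advances by at most $c(M^{p-2}\tau)^{1/p}$ during $(s,s+\tau)$, where $M=\sup|u|$. Inserting (1) and summing over dyadic intervals gives (2), and conservation of mass follows.
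\end{proof}

\section{Attainable states and space-time oscillations}\label{S3}

In this section and the next, $p>4$. For $\La\ge p$, let $\A$ be the set of maps $A:\R^n\to\R^n$ that are smooth away from $0$, satisfy $A(s\xi)=|s|^{p-2}sA(\xi)$, and obey \eqref{str} with $\La_0=1/\La$, $\La_1=\La$. This set is convex and contains $A_0(\xi)=|\xi|^{p-2}\xi$.

A \emph{state} is a quadruple $Z=(\xi,E,\zeta,F)\in(\R^n)^4$. It records the gradient and flux of one solution, and the differences of the gradients and fluxes of two solutions. Its \emph{defect} with respect to $A\in\A$ is
\[
\dd(A,Z)=|A(\xi)-E|^{p'}+|A(\xi+\zeta)-E-F|^{p'}.
\]
The defect is Lipschitz in $Z$ on bounded sets, uniformly in $A\in\A$.

Let $O\subset\R^{n+1}$ be open. An \emph{operator field} in $O$ is a finite sum
\[
\ba=A_0+\sum_i\vartheta_i(x,t)(A_i-A_0),\qquad A_i\in\A,\quad 0\le\vartheta_i\in C_c^\infty(O),\quad\sum_i\vartheta_i\le1.
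\]
It takes values in $\A$. A \emph{perturbation} in $O$ is a field $P=(D\phi,X,D\psi,Y)$, where $\phi,\psi\in C_c^\infty(O)$, $X,Y\in C_c^\infty(O;\R^n)$ and
\begin{equation}\label{con}
\phi_t=\ddiv X,\qquad\psi_t=\ddiv Y.
\end{equation}
By \eqref{con}, the functions $\phi,\psi,X,Y$ have integral zero.

\begin{definition}
A state $Z$ is \emph{attainable}, written $Z\in\K$, if for every $\ep>0$ there are an operator field $\ba$ and a perturbation $P$ in the unit cube of $\R^{n+1}$ with $\int\dd(\ba,Z+P)\,dx\,dt<\ep$.
\end{definition}

The set $\K$ increases with $\La$ and contains every $Z$ with $\dd(A,Z)=0$ for some $A\in\A$. It is invariant under
\begin{equation}\label{hom}
(\xi,E,\zeta,F)\mapsto(s\xi,s^{p-1}E,s\zeta,s^{p-1}F),\qquad s>0.
\end{equation}

\begin{lemma}\label{patch}
Let $O$ be bounded and open, and let $Z$ be a bounded measurable field on $O$ with values in $\K$ almost everywhere. For every $\ep>0$ there are an operator field $\ba$ and a perturbation $P$ in $O$ with $\int_O\dd(\ba,Z+P)\,dx\,dt<\ep$.
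\end{lemma}

\begin{proof}
Let $z_0$ be a Lebesgue point of $Z$ with respect to parabolic cubes, with $Z(z_0)\in\K$. Choose $\ba,P$ for $Z(z_0)$ with error less than $\ep'$. Transplant them to the cube centered at $z_0$ with space sides $r$ and time side $r^2$. The rescaling $\phi\mapsto r\phi(x/r,t/r^2)$, $X\mapsto X(x/r,t/r^2)$, and likewise for $\psi,Y$, preserves \eqref{con}. For all small $r$, the mean of $\dd(\ba,Z+P)$ over this cube is less than $2\ep'$. By Vitali's theorem, finitely many disjoint such cubes cover $O$ up to a set of measure less than $\ep'$. On that set take $\ba=A_0$ and $P=0$. The total error is at most $c\ep'$, with $c$ independent of $\ep'$.
\end{proof}

\begin{lemma}\label{mix}
Let $Z=\bar Z+(D\phi,X,D\psi,Y)$ be a bounded field on $\R^{n+1}$, where $\bar Z$ is constant and $\phi,\psi,X,Y$ are periodic with respect to some lattice, have mean zero, and satisfy \eqref{con} in distributions. If $Z\in\K$ almost everywhere, then $\bar Z\in\K$.
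\end{lemma}

\begin{proof}
Apply Lemma \ref{patch} in a period cell, extend $\ba$ and $P$ periodically, and mollify $Z+P$. We may thus replace $Z$ by a smooth field of the same form, with the same $\bar Z$, such that the mean of $\dd(\ba,Z)$ is less than $\ep$.

The space-time field $(\phi,-X)$ is periodic, divergence free and of mean zero. Hence it is the divergence of a smooth periodic antisymmetric matrix. This means $\phi=\ddiv\pi$ and $X=\pi_t+\ddiv S$, with a periodic vector field $\pi$ and a periodic antisymmetric $n\times n$ matrix $S$. Write $g^\delta=g(x/\delta,t/\delta^2)$, take a cutoff $0\le\eta\le1$ compactly supported in the unit cube, and set
\[
\phi_\delta=\ddiv(\delta^2\eta\pi^\delta),\qquad X_\delta=\partial_t(\delta^2\eta\pi^\delta)+\ddiv(\delta\eta S^\delta).
\]
Then $\partial_t\phi_\delta=\ddiv X_\delta$, $D\phi_\delta=\eta(D\phi)^\delta+O(\delta)$ and $X_\delta=\eta X^\delta+O(\delta)$. Treat $\psi,Y$ in the same way, and use the operator field $A_0+\eta(\ba^\delta-A_0)$. As $\delta\to0$, the upper limit of the error is at most $\ep+c|\{\eta\ne1\}|$, with $c$ independent of $\eta$.
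\end{proof}

Lemma \ref{mix} applies in particular to time independent periodic fields in which $\xi,\zeta$ are curl free and $E,F$ are divergence free.

If $E\cdot\xi>0$, the symmetric matrix
\begin{equation}\label{Smat}
S[\xi,E]=\frac{E\otimes E}{E\cdot\xi}+I-\frac{\xi\otimes\xi}{|\xi|^2}
\end{equation}
maps $\xi$ to $E$. If $|\xi|^2+|E|^2\le KE\cdot\xi$, its eigenvalues lie between positive constants depending only on $K$.

We call a state \emph{$K$-elliptic} if $\xi\ne0$, its four vectors lie in a two-dimensional subspace $\Pi$, and
\[
E\cdot\xi\ge K^{-1}|\xi|^p,\quad|E|\le K|\xi|^{p-1},\quad|\xi|^{p-2}|\zeta|^2+|\xi|^{2-p}|F|^2\le KF\cdot\zeta.
\]
A homogeneous operator ties $F$ to $E$ through Euler's identity. The next lemma shows that oscillations in space and time remove this restriction.

\begin{lemma}\label{ell}
For every $K\ge1$ there are $\La$ and $\ep>0$ such that every $K$-elliptic state with $|\zeta|\le\ep|\xi|$ belongs to $\K$.
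\end{lemma}

\begin{proof}
By \eqref{hom} we may take $|\xi|=1$. Constants in this proof depend only on $n,p,K$. Put
\[
S=(E\cdot\xi)^{(2-p)/p}S[\xi,E],\qquad A_1(z)=(Sz\cdot z)^{(p-2)/2}Sz.
\]
Then $A_1\in\A$ for large $\La$, $A_1(\xi)=E$ and $DA_1(\xi)\xi=(p-1)E$. The matrix $DA_1(\xi)$ preserves $\Pi$ and $\Pi^\perp$. If $\zeta=0$, then $F=0$ and we are done. Otherwise write $(\zeta,F)=\varsigma(\hat\zeta,\hat F)$ with $|\hat\zeta|=1$, choosing the sign of $\varsigma$ so that
\[
\mathfrak c:=(p-1)E\cdot\hat\zeta+\hat F\cdot\xi\le0.
\]
Note that $|\hat F|\le K$ and $\hat F\cdot\hat\zeta\ge1/K$.

\emph{Step 1. The case $\mathfrak c=0$.} For real $\alpha,\beta$ we have
\[
\big(\alpha(p-1)E+\beta\hat F\big)\cdot(\alpha\xi+\beta\hat\zeta)\ge(\alpha^2+\beta^2)/K.
\]
Hence $\xi,\hat\zeta$ are uniformly independent, and the linear map $M$ of $\Pi$ with $M\xi=(p-1)E$, $M\hat\zeta=\hat F$ is bounded and uniformly positive definite. Define a matrix $N$ by
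\[
N\xi=0,\qquad N|_{\Pi^\perp}=0,\qquad N\zeta=|\xi+\zeta|^{2-p}\big(E+F-A_1(\xi+\zeta)\big).
\]
By Taylor's formula, $|N|\le c$, and $DA_1(\xi)+N=M+O(|\zeta|)$ on $\Pi$. So $DA_1(\xi)+N$ is uniformly positive definite on $\R^n$ when $\ep$ is small.

Given a small $r_0$, take a smooth cutoff $0\le\eta\le1$ that equals $1$ on $[0,r_1]$, vanishes for $s\ge r_0$, and satisfies $|s\eta'(s)|\le r_0$; here $r_1=r_1(r_0)>0$. Set
\[
A(z)=A_1(z)+\eta\big(|z\wedge\xi|/|z|\big)\,|z|^{p-2}Nz.
\]
This map is odd and homogeneous. If $|z|=1$ and $|z\wedge\xi|\le r_0$, then $|Nz|\le c|z\wedge\xi|$ gives
\[
DA(z)=(1-\eta)DA_1(\xi)+\eta\big(DA_1(\xi)+N\big)+O(r_0).
\]
Fix $r_0$ small. Then $A\in\A$ for large $\La$, and $\dd(A,Z)=0$ if $\ep\le r_1/2$.

\emph{Step 2. The case $|\xi\wedge\hat\zeta|\ge1/K$.} Put
\[
d=\hat\zeta-\xi,\qquad q_0=\hat F\cdot\hat\zeta+(p-1)E\cdot\xi,\qquad q=(\hat F-(p-1)E)\cdot d=q_0-\mathfrak c.
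\]
Then $c^{-1}\le q_0/q\le1$. Define $\beta\in[0,1)$ by $\sqrt{1-\beta^2}=q_0/q$. The functions $h_1(y)=1+\beta\cos y$ and $h_2=q_0/(qh_1)$ both have mean $1$. Since $p\ne2$, there are $2\pi$-periodic functions $\phi,\psi$ of mean zero with
\[
(p-1)\phi-\psi=q(h_1-1),\qquad\dot\psi-\dot\phi=h_2-1,
\]
where the dot denotes $d/dy$. With $y=d\cdot x-t$, set $\xi'=\xi+\dot\phi\,d$ and $\hat\zeta'=\hat\zeta+\dot\psi\,d$. Define $E',\hat F'\in\Pi$ by
\begin{align*}
E'\cdot d&=E\cdot d-\phi,&E'\cdot\xi&=E\cdot\xi-\dot\phi\,(E\cdot d-\phi),\\
\hat F'\cdot d&=\hat F\cdot d-\psi,&\hat F'\cdot\hat\zeta&=\hat F\cdot\hat\zeta-\dot\psi\,(\hat F\cdot d-\psi).
\end{align*}
These fields are bounded by $c$ and have means $E,\hat F$. They satisfy $\phi_t=\ddiv E'$ and $\psi_t=\ddiv\hat F'$. Moreover, at every point,
\[
E'\cdot\xi'=E\cdot\xi,\quad\hat F'\cdot\hat\zeta'=\hat F\cdot\hat\zeta,\quad(\hat F'-(p-1)E')\cdot(\hat\zeta'-\xi')=qh_1h_2=q_0.
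\]
It follows that $|\xi'|\ge1/c$ and $(p-1)E'\cdot\hat\zeta'+\hat F'\cdot\xi'=0$. So the states $(\xi',E',\varsigma\hat\zeta',\varsigma\hat F')$ fall under Step 1, with a larger $K$. Lemma \ref{mix} applies.

\emph{Step 3. The general case.} Let $\delta=1/(2K^2)$, and let $\nu\in\Pi$ be a unit vector orthogonal to $\xi$. If $|\hat\zeta\cdot\nu|\ge\delta/2$, use Step 2 with a larger $K$. Otherwise the states $(\xi,E,\zeta\pm\delta|\zeta|\nu,F)$ fall under Step 2, again with a larger $K$. Alternate them in layers of equal width normal to $\nu$ and use Lemma \ref{mix}.
\end{proof}

We now turn to the barriers.

\begin{lemma}\label{meander}
There is an absolute constant $c_\star\in(0,1/2)$ with the following property. For arbitrarily large $L$ there is an orientation preserving diffeomorphism $\Phi(s,y)$ of $\R^2$, commuting with integer translations, such that
\[
D\Phi=L\,\mathcal R\diag(h,1)\quad\text{for }|y|\le\omega/2,\qquad\omega:=c_\star L^{-2},
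\]
where $\mathcal R=\mathcal R(s)$ is a rotation and $h=h(s,y)\in[1/2,2]$.
\end{lemma}

\begin{proof}
Take the vertical segments $\{j/(2l)\}\times[-\frac14,\frac14]$, $j\in\mathbb Z$, with $l$ a large integer. Join consecutive ones, alternately at the top and at the bottom, by copies of a fixed smooth U-turn scaled by $1/(2l)$. This gives a smooth periodic curve of length $L=l+O(1)$ per period. For some absolute $c_\star$, it has curvature at most $L/c_\star$ and an embedded tubular neighborhood of radius $c_\star/L$. Parametrize it by $\Gamma(s)$ with $|\Gamma'|=L$, and set $\Phi(s,y)=\Gamma(s)+Ly\,\mathbf n(s)$ for $|y|\le\omega/2$, where $\mathbf n$ is the left unit normal. The differential has the stated form. On the torus $\R^2/\mathbb Z^2$ this is an orientation preserving embedding of an annulus whose core is isotopic to the horizontal circle. By isotopy extension and uniqueness of tubular neighborhoods, it extends to a diffeomorphism isotopic to the identity. Lift it to $\R^2$.
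\end{proof}

In the next two statements, $e_1,e_2$ is any orthonormal pair in $\R^n$, and
\begin{equation}\label{frame}
\xi=|\xi|e_1\ne0,\quad E=c_0|\xi|^{p-2}\xi,\quad\zeta=\zeta_1e_1+\zeta_2e_2,\quad F=F_1e_1+F_2e_2.
\end{equation}

\begin{lemma}\label{diagl}
There is an integer $k=k(p)\ge1$ with the following property. For every $K\ge1$ there are $\La$ and $\ep>0$ such that a state \eqref{frame} belongs to $\K$ whenever
\[
F_i=c_i|\xi|^{p-2}\zeta_i,\quad c_0,c_1\in[1/K,K],\quad0<c_2\le K,\quad|\zeta|\le\ep c_2^k|\xi|.
\]
\end{lemma}

\begin{proof}
Let $K_0=2^{p-1}$; we may assume $K\ge K_0$. Since $p>4$, we can fix $L$ in Lemma \ref{meander} with
\begin{equation}\label{H}
H:=\omega L^{p-2}=c_\star L^{p-4}\ge2K_0.
\end{equation}
Choose $k$ with $2^k\ge2/\omega$, and put $\kappa_0=1/(2K_0H)$. These choices depend only on $p$.

We prove the assertion for $c_2\ge2^{-j}\kappa_0$ by induction on $j$, with $\La$ and $\ep$ independent of $j$. For $j=0$ it follows from Lemma \ref{ell}. Let $2^{-j-1}\kappa_0\le c_2<\kappa_0$ and $|\xi|=1$. We identify the span of $e_1,e_2$ with $\R^2$. All fields below are constant in the other directions and in time.

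Define $1$-periodic functions $b_0,b_1,b_2$ of $y$ as follows. For $|y|\le\omega/2$, set
\[
b_0=b_1=\frac{K_0L^{2-p}}K,\qquad b_2=\frac{\omega c_2}{1-(1-\omega)c_2}\in[\omega c_2,2\omega c_2].
\]
On the rest of the period, set $b_2=1$, and let $b_0,b_1$ be the constants that give the means $c_0,c_1$. By \eqref{H}, these constants lie in $[1/(2K),2K]$. The mean of $1/b_2$ is $1/c_2$. Therefore the fields
\[
\xi^*=(1,0),\quad E^*=(b_0,0),\quad\zeta^*=(\zeta_1,c_2\zeta_2/b_2),\quad F^*=(b_1\zeta_1,c_2\zeta_2)
\]
have means $\xi,E,\zeta,F$. Here $\xi^*,\zeta^*$ are curl free, $E^*,F^*$ are divergence free, and $F^*=\diag(b_1,b_2)\zeta^*$. With $\mathcal T=D\Phi$, define $Z'=(\xi',E',\zeta',F')$ by
\[
Z'\circ\Phi=\Big(\mathcal T^{-\top}\xi^*,\ \frac{\mathcal TE^*}{\det\mathcal T},\ \mathcal T^{-\top}\zeta^*,\ \frac{\mathcal TF^*}{\det\mathcal T}\Big).
\]
This change of variables preserves the curl and divergence constraints. It also preserves the means, because $\Phi-\mathrm{id}$ is periodic. By Lemma \ref{mix}, it remains to show $Z'\in\K$ almost everywhere.

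Outside the image of the strips we have $|\zeta^*|\le|\zeta|$. There $Z'$ is $K'$-elliptic and $|\zeta'|\le K'\ep|\xi'|$, where $K'=K'(p,K)$. Lemma \ref{ell} applies, with constants independent of $j$.

In the image of the strips, $Z'$ has the form \eqref{frame} in the frame $\mathcal Re_1,\mathcal Re_2$, and $F_i'=c_i'|\xi'|^{p-2}\zeta_i'$. A direct computation gives
\[
|\xi'|=\frac1{Lh},\qquad c_0'=c_1'=\frac{K_0h^{p-1}}K,\qquad c_2'=b_2L^{p-2}h^{p-3}.
\]
Thus $c_0',c_1'\in[1/K,K]$, and by \eqref{H}
\[
2c_2\le Hc_2/K_0\le c_2'\le2K_0Hc_2\le1.
\]
Finally,
\[
|\zeta'|/|\xi'|\le2|\zeta^*|\le2|\zeta|/\omega\le\ep(2c_2)^k\le\ep(c_2')^k.
\]
The induction hypothesis applies.
\end{proof}

\begin{proposition}\label{deg}
Let $k=k(p)$ be as in Lemma \ref{diagl}. For every $K\ge1$ there are $\La$ and $\ep>0$ such that a state \eqref{frame} with $c_0\in[1/K,K]$ belongs to $\K$ whenever, for some $\kappa\in(0,1]$,
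\begin{gather}
|\xi|^{p-2}(\zeta_1^2+\kappa\zeta_2^2)+|\xi|^{2-p}(F_1^2+\kappa^{-1}F_2^2)\le KF\cdot\zeta,\label{deg1}\\
|\zeta|\le\ep\kappa^{k+1}|\xi|.\label{deg2}
\end{gather}
\end{proposition}

\begin{proof}
We may assume $|\xi|=1$ and $\zeta\ne0$, and we work in the span of $e_1,e_2$. Let $I_\kappa=\diag(1,\sqrt\kappa)$, $\hat\zeta=I_\kappa\zeta$ and $\hat F=I_\kappa^{-1}F$. By \eqref{deg1}, the eigenvalues $\lambda_1\le\lambda_2$ of $S[\hat\zeta,\hat F]$ lie between positive constants depending only on $K$. Let $\nu_1,\nu_2$ be corresponding orthonormal eigenvectors. The numbers
\[
\sigma^\pm=\lambda_2\pm\sqrt{\lambda_2^2-\lambda_1\lambda_2}\in[\lambda_1/2,2\lambda_2]
\]
have harmonic mean $\lambda_1$ and arithmetic mean $\lambda_2$. Set
\[
\zeta^\pm=I_\kappa^{-1}\Big(\frac{\lambda_1}{\sigma^\pm}(\hat\zeta\cdot\nu_1)\nu_1+(\hat\zeta\cdot\nu_2)\nu_2\Big),\qquad F^\pm=\sigma^\pm I_\kappa^2\zeta^\pm.
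\]
The average of the two pairs $(\zeta^\pm,F^\pm)$ is $(\zeta,F)$. The jump $\zeta^+-\zeta^-$ is parallel to $I_\kappa^{-1}\nu_1$, and $F^+-F^-$ is orthogonal to it. Also $|\zeta^\pm|\le2\kappa^{-1/2}|\zeta|\le2\ep\kappa^k$. So Lemma \ref{diagl} applies to $(\xi,E,\zeta^\pm,F^\pm)$, with $c_1=\sigma^\pm$ and $c_2=\sigma^\pm\kappa$. Alternate these states in layers normal to $I_\kappa^{-1}\nu_1$ and use Lemma \ref{mix}.
\end{proof}

It is essential that $k$ does not depend on $K$, because $K$ will be chosen after $k$.

\section{Self-similar profiles}\label{S4}

For $y\in\R^n\setminus\{0\}$ write
\[
r=|y|,\quad\varrho=r^{p'},\quad s=y_n/r,\quad\be=y/r,\quad\bt=e_n-s\be,
\]
where $e_n$ is the last coordinate vector. Then $\bt\perp\be$, $|\bt|^2=1-s^2$ and $Ds=\bt/r$. Fix the odd integer $\gamma=2k+3\ge5$ and define
\[
U=U_0(1-\varrho)_+^{\frac{p-1}{p-2}},\qquad W=\varrho(1-\varrho)_+^\gamma s^\gamma,\qquad R=\frac{1-\varrho}{\gamma\varrho},
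\]
where $U_0$ is chosen so that $\int U\,dy=1$. For $0<r<1$ put
\[
\mathcal F=\theta rW\Big\{\Big(R-1-\frac{\gamma+n}{n-1}|\bt|^2R\Big)\be+\frac{nR-p'(1+1/\gamma)}{n-1}\,s\,\bt\Big\},
\]
and put $\mathcal F=0$ elsewhere. The functions $U,W$ are Lipschitz, $\mathcal F$ is continuous, and $W$ is odd in $y_n$. The Barenblatt profile $U$ satisfies $c_0|DU|^{p-2}DU=-\theta yU$ for a constant $c_0=c_0(n,p)>0$.

\begin{lemma}\label{prof}
We have $\ddiv(\mathcal F+\theta yW)=0$ in $\R^n$. There are $\La$ and $\ep_1>0$, depending only on $n,p$, such that $U+\ep_1W\ge0$ and
\[
(DU,\,-\theta yU,\,\ep_1DW,\,\ep_1\mathcal F)\in\K\quad\text{almost everywhere.}
\]
\end{lemma}

\begin{proof}
Let $f=\varrho(1-\varrho)^\gamma$ and $g=nR-p'(1+1/\gamma)$. For $0<r<1$,
\[
\frac{n-1}\theta(\mathcal F+\theta yW)=rfR\,s^\gamma\big(n-1-(\gamma+n)|\bt|^2\big)\be+rfg\,s^{\gamma+1}\bt.
\]
The divergence vanishes because
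\[
r^{1-n}(r^nfR)'=fg,\qquad r\ddiv(s^{\gamma+1}\bt)=s^\gamma\big((\gamma+n)|\bt|^2-(n-1)\big).
\]
By continuity of the field, the identity holds in distributions on $\R^n$.

For $r>1$ the state is zero. For $0<r<1$ and $0<|s|<1$ we use Proposition \ref{deg} with $e_1=-\be$, $e_2=\bt/|\bt|$ and $\kappa=s^2$. We have
\[
|DU|^{p-2}=c\,r^2R,\qquad DW=\frac Wr\Big(\frac{p'(R-1)}R\be+\frac\gamma s\bt\Big),
\]
and hence
\[
\mathcal F\cdot DW=\theta W^2\Big\{\frac{p'(R-1)^2}R+\frac{|\bt|^2}{n-1}\Big[\big(\gamma(n-p')-np'\big)R+p'(n-1)\Big]\Big\}.
\]
Since $p'<4/3$, $n\ge2$ and $\gamma\ge5$, we have $\gamma(n-p')>np'$. Therefore
\begin{equation}\label{low}
\mathcal F\cdot DW\ge c^{-1}W^2\Big\{\frac{(R-1)^2}R+|\bt|^2(R+1)\Big\}.
\end{equation}
On the other hand, the left-hand side of \eqref{deg1} with $(\xi,\zeta,F)=(DU,DW,\mathcal F)$ is at most
\[
cW^2\Big\{\frac{(R-1)^2}R+|\bt|^2\Big(R+\frac1R\Big)\Big\}.
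\]
As $1/R\le2(R-1)^2/R+2R$, inequality \eqref{low} yields \eqref{deg1} with $K=K(n,p)$. This condition is unaffected by the factor $\ep_1$. Finally,
\[
|DW|\le c\,r^{p'-1}(1-\varrho)^{\gamma-1}|s|^{\gamma-1}\le c\,\kappa^{k+1}|DU|,\qquad|W|\le cU.
\]
So \eqref{deg2} and $U+\ep_1W\ge0$ hold for small $\ep_1$.
\end{proof}

For $t>0$ and $y=xt^{-\theta}$, define
\[
\bar u=t^{-n\theta}U(y),\quad\bar E=-\frac{\theta x}t\bar u,\quad\bar w=\ep_1t^{-n\theta}W(y),\quad\bar F=\ep_1t^{(1-n)\theta-1}\mathcal F(y),
\]
and $\bar v=\bar u+\bar w$. Lemma \ref{prof} and \eqref{hom} give
\[
\bar u_t=\ddiv\bar E,\qquad\bar w_t=\ddiv\bar F,\qquad\bar Z:=(D\bar u,\bar E,D\bar w,\bar F)\in\K\ \text{ a.e.}
\]
Both $\bar u(t)$ and $\bar v(t)$ are probability densities supported in $\{|x|\le t^\theta\}$. Their $L^1$ distance is the constant $\eta_0:=\ep_1\|W\|_1>0$.

\begin{proposition}\label{two}
There is an operator $\ba$ with values in $\A$, smooth for $\xi\ne0$ and $(x,t)\ne(0,0)$, with the following property. For $i\in\mathbb Z$, let $u^i,v^i$ solve the Cauchy problem for $t\ge2^i$ with initial values $\bar u(2^i),\bar v(2^i)$. Then
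\[
\|u^i(t)-v^i(t)\|_1\ge\eta_0/2\qquad\text{for all }t\ge2^i.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{patch} to $\bar Z$ in $O_j=\{2^j<t<2^{j+1},\ |x|<t^\theta\}$, $j\in\mathbb Z$, with an error $\delta_j$ to be chosen. Let $\ba$ be the resulting operator field in each $O_j$, and $\ba=A_0$ elsewhere. The sets $O_j$ are locally finite away from the origin, so $\ba$ has the stated smoothness.

Let $(D\phi,X,D\psi,Y)$ be the perturbation in $O_j$. The function $\tilde u=\bar u+\phi$ satisfies $\tilde u_t=\ddiv(\bar E+X)$, and it equals $\bar u$ at the times $2^j$ and $2^{j+1}$. By \eqref{en}, $\|u^j-\bar u\|_2^2\le c\delta_j$ at time $2^{j+1}$. Both functions are probability densities, so at that time
\[
\|u^j-\bar u\|_1=2\|(\bar u-u^j)_+\|_1\le c\,|\supp\bar u(2^{j+1})|^{1/2}\delta_j^{1/2}\le2^{-|j|}\eta_0/12
\]
for a suitable $\delta_j$. The same argument, with $\bar v+\phi+\psi$, applies to $v^j-\bar v$. By \eqref{contr} these errors add up. Thus at all times $2^j$, $j\ge i$, both $\|u^i-\bar u\|_1$ and $\|v^i-\bar v\|_1$ are at most $\eta_0/4$. This proves the claim at those times, and \eqref{contr} gives it at all others.
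\end{proof}

\section{$L^1$-decay estimates for $p\le4$}\label{S5}

\begin{proposition}\label{decay}
Let $n\ge2$ and $2<p\le4$. For every $\eta>0$ there is $T_\eta=T_\eta(n,p,\La_0,\La_1)$ with the following property. If $\ba$ satisfies \eqref{str} and $u,v$ solve the Cauchy problem with bounded probability densities supported in $B_1$ as initial data, then
\[
\|u(t)-v(t)\|_1\le\eta\qquad\text{for all }t\ge T_\eta.
\]
\end{proposition}

\begin{proof}
Suppose not. By \eqref{contr}, for every large integer $J$ there are an operator and solutions $u,v$ as above such that $w=u-v$ satisfies
\begin{equation}\label{mass}
\int w_+(t)\,dx=\int w_-(t)\,dx>\eta/2\qquad\text{for }t\le2^J.
\end{equation}
Put
\[
z=u+v,\qquad G=|Du|+|Dv|,\qquad F=\ba(Du,x,t)-\ba(Dv,x,t).
\]
Constants below are independent of $J$. By Lemma \ref{basic} and the energy inequality, for $t\ge1$,
\begin{equation}\label{bds}
|w|\le z\le ct^{-n\theta},\qquad\supp z(t)\subset B_{ct^\theta},\qquad\int_t^\infty\!\!\int G^p\,dx\,d\tau\le ct^{-n\theta}.
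\end{equation}

\emph{Step 1. A logarithmic estimate.} Approximate $w_+$ by smooth convex functions of $w$, and use Steklov averages. This gives a nonnegative measure $\nu$ of total mass at most $1$ such that
\begin{equation}\label{kato}
\partial_tw_\pm=\pm\ddiv(F\mathbf 1_{\{\pm w>0\}})-\nu.
\end{equation}
It does not charge time slices, since $\int w_+(t)\,dx$ is continuous. Testing with the truncation of $w$ at height $\delta$ gives
\begin{equation}\label{trunc}
\iint_{\{|w|<\delta\}}F\cdot Dw\,dx\,dt\le2\delta.
\end{equation}
Let $\ep=J^{-1/2}$, $\ell=\log(1/\ep)$, $\ep_t=\ep t^{-n\theta}$, and
\[
\chi=\ell^{-1}\log(1+w_+/\ep_t).
\]
This definition is invariant under \eqref{scal}, and $0\le\chi\le1+c/\ell$ for $t\ge1$. The same approximation yields
\begin{equation}\label{chi}
\chi_t=\ddiv Y+\mathcal D-\frac\nu{\ell\ep_t},
\end{equation}
where
\[
Y=\frac{F\mathbf 1_{\{w>0\}}}{\ell(\ep_t+w_+)},\qquad\mathcal D=\frac1\ell\Big(\frac{F\cdot Dw_+}{(\ep_t+w_+)^2}+\frac{n\theta}t\frac{w_+}{\ep_t+w_+}\Big)\ge0.
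\]
By \eqref{mon},
\begin{equation}\label{YD}
|Y|\le cG^{p-2}|D\chi|,\qquad G^{p-2}|D\chi|^2\le c\,\mathcal D/\ell.
\end{equation}
Let $S_i=\R^n\times(2^i,2^{i+1})$, $i\ge0$. Integrating \eqref{chi} over $S_0$ and using \eqref{bds} and \eqref{YD}, we find
\begin{equation}\label{fish}
\iint_{S_0}G^{p-2}|D\chi|^2\,dx\,dt\le\frac c\ell\Big(1+\frac{\nu(S_0)}\ep\Big).
\end{equation}
By \eqref{scal}, a corresponding estimate holds on each $S_i$.

\emph{Step 2. Choice of a time scale.} Multiply \eqref{chi} by $z$, multiply the equation for $z$ by $\chi$, and add. This is again justified by smoothing $w_+$. The two gradient terms are bounded by $cG^{p-1}|D\chi|$, and $z/\ep_t\le c/\ep$. The Cauchy--Schwarz inequality, \eqref{bds} and \eqref{fish} give
\[
\iint_{S_i}z\mathcal D\,dx\,dt\le\Big[\int z\chi\,dx\Big]_{t=2^i}^{t=2^{i+1}}+c\ell^{-1/2}+\frac{c\,\nu(S_i)}\ep.
\]
We derived this for $i=0$, and every term is invariant under \eqref{scal}. Since $0\le\int z\chi\,dx\le c$, summation gives
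\[
\sum_{i=0}^{J-1}\Big(\iint_{S_i}z\mathcal D\,dx\,dt+\frac{\nu(S_i)}\ep\Big)\le c+cJ\ell^{-1/2}+c\sqrt J\le cJ\ell^{-1/2}.
\]
Hence there is a block of $2\lfloor\ell^{1/4}\rfloor$ consecutive indices over which the sum is at most $c\ell^{-1/4}$. Use \eqref{scal} to move the middle time of this block to $t=1$, and attach the index $J$ to the rescaled objects.

On every slab $\R^n\times[t_1,t_2]$ with $0<t_1<t_2<\infty$, the bounds \eqref{mass} and \eqref{bds} now hold for large $J$, and
\begin{equation}\label{small}
\iint\frac{d\nu_J}\ep+\iint\Big(z_J\mathcal D_J+G_J^{p-2}|D\chi_J|^2\Big)dx\,dt\longrightarrow0.
\end{equation}
Since the supports are bounded and $0\le4-p\le p$, it follows that on such a slab
\begin{equation}\label{jac}
\iint|D\chi_J||Dz_J|\le\Big(\iint G_J^{p-2}|D\chi_J|^2\Big)^{1/2}\Big(\iint_{\supp z_J}G_J^{4-p}\Big)^{1/2}\longrightarrow0.
\end{equation}
This is the only use of $p\le4$. Similarly, $Y_J\to0$ in $L^1$.

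\emph{Step 3. The limit has a stationary interface.} By Lemma \ref{basic}(3), along a subsequence $u_J\to u$ and $v_J\to v$ locally uniformly in $\R^n\times(0,\infty)$, and $\chi_J\rightharpoonup\chi$ weakly-$*$ in $L^\infty_{\rm loc}$. From now on, symbols without index refer to the limit. The first two bounds in \eqref{bds} hold for all $t>0$.

We may also assume that $\pm F_J\mathbf 1_{\{\pm w_J>0\}}\rightharpoonup F^\pm$ in $L^{p'}$ on every slab. By \eqref{mon} and \eqref{trunc}, the integral of $|F_J|$ over the part of a slab where $|w_J|<\delta$ is at most $c\sqrt\delta$. Together with \eqref{kato} and \eqref{small}, this gives
\begin{equation}\label{lim}
\partial_tw_\pm=\ddiv F^\pm,\qquad F^\pm=0\ \text{ a.e. in }\{w_\pm=0\},\qquad\int w_\pm(t)\,dx=\sigma,
\end{equation}
with a constant $\sigma\ge\eta/2$.

Lemma \ref{basic}(4) passes to the limit. If $u(x,s)>0$, the waiting time $\tau$ in that lemma depends continuously on $R$ and takes every positive value. So $u(x,t)>0$ for all $t>s$. Taking $B_R(0)\supset\supp u(1)$, we also see that $u(0,t)>0$ for some $t$. The same holds for $v$. Thus the open set $\{z>0\}$ meets the axis $\{x=0\}$, and its nonempty sections in $t$ are half-lines.

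In $\{z>0\}$, \eqref{small} shows that $\mathcal D_J\to0$ in $L^1_{\rm loc}$. Hence \eqref{chi} gives $\chi_t=0$ there, and so $\chi=\chi_0(x)$ a.e.\ in $\{z>0\}$. Define
\[
\Sigma^\pm=\{x:\ \pm w(x,t)>0\text{ for some }t>0\}.
\]
Since $\chi_J\to1$ in $\{w>0\}$ and $\chi_J\to0$ in $\{w<0\}$, we have $\chi_0=1$ a.e.\ in $\Sigma^+$ and $\chi_0=0$ a.e.\ in $\Sigma^-$. As $0\le\chi_J\le1+o(1)$, weak convergence to these extreme values is strong:
\begin{equation}\label{strong}
\chi_J\to\chi_0\quad\text{locally in measure on }\{(x,t):\ z>0,\ x\in\Sigma^+\cup\Sigma^-\}.
\end{equation}

\emph{Step 4. Two test functions.} Choose $b>0$, a bounded interval $I$ with closure in $(0,\infty)$, and a ball $B$ centered at $0$ such that $z>3b$ on $B\times I$. Let $g(z)=\min\{(z-b)_+,b\}$ and
\[
\Psi(x)=\int_Ig(z)\,dt,\qquad X_J(x)=\int_I\chi_J\,Dg(z_J)\,dt.
\]
The function $\Psi\in W^{1,p}(\R^n)$ has compact support and equals $b|I|$ on $B$. For large $J$, the fields $X_J$ are bounded in $L^p$, have uniformly bounded supports, and vanish on $B$. Their curl is $\int_ID\chi_J\wedge Dg(z_J)\,dt$, which tends to zero in $L^1$ by \eqref{jac}. A weak limit of $X_J$ is therefore a gradient $D\phi$. Because $n\ge2$, the exterior of a ball is connected, and we can choose $\phi\in W^{1,p}(\R^n)$ with compact support. It is constant on $B$.

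For large $J$, $Dg(z_J)$ vanishes a.e.\ on $\{z=0,\ t\in I\}$. So \eqref{strong} gives
\[
D\phi=0\ \text{ a.e. in }\Sigma^-,\qquad D(\Psi-\phi)=0\ \text{ a.e. in }\Sigma^+.
\]
Test the equation for $w_-$ in \eqref{lim} with $\phi$. Since $F^-$ vanishes for $x\notin\Sigma^-$, the integral $\int\phi\,w_-(t)\,dx$ is constant in $t$. For small $t$ it equals $\sigma\phi(0)$, because $\supp w(t)\subset B$. As $t\to\infty$ it is bounded by $ct^{-n\theta}\|\phi\|_1\to0$. Hence $\phi(0)=0$. Testing the equation for $w_+$ with $\Psi-\phi$ gives $(\Psi-\phi)(0)=0$ in the same way. This contradicts $\Psi(0)=b|I|>0$.
\end{proof}

\section{Uniqueness and nonuniqueness for measure data problems}\label{S6}

\subsection{Proof of Theorem \ref{T1}}
Translate so that the pole is the origin, and take $\ba$ from Proposition \ref{two}. For large $m$ put $s_m=2^{-m}$, choose $0<h_m<s_m$, and set
\[
\mu_m^\tau=h_m^{-1}\mathbf 1_{(s_m-h_m,s_m)}(t)\,\big(\bar u+\tau\bar w\big)(x,s_m),\qquad0\le\tau\le1.
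\]
These are bounded probability densities. Their supports lie in $\{t>0\}$ and shrink to the origin. If the origin is not in $Q\cup\partial_pQ$, then it lies outside $\overline Q$ or on the top of $Q$, and $\mu_m^\tau(Q)=0$ for large $m$. So \eqref{tv} holds.

Let $u_m^\tau\ge0$ be the corresponding solutions of \eqref{pde}. Apply \eqref{en} on $(s_m-h_m,s_m)$ with $\tilde E=0$ and $\tilde u$ the time primitive of $\mu_m^\tau$. The right-hand side is $O(h_m)$ for fixed $m$. We can thus choose $h_m$ so that
\[
\|u_m^\tau(s_m)-(\bar u+\tau\bar w)(s_m)\|_1\le1/m.
\]
By Lemma \ref{basic}(2), there is $t_1>0$, independent of $m$, such that the solutions $u^{-m},v^{-m}$ of Proposition \ref{two} are supported in $\Omega$ for $s_m\le t\le t_1$. We take $t_1$ smaller than the final time. These solutions then solve the Dirichlet problem, and \eqref{contr} gives
\begin{equation}\label{apart}
\|u_m^0(t)-u_m^1(t)\|_1\ge\eta_0/2-2/m\qquad\text{for }s_m\le t\le t_1.
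\end{equation}
By \eqref{contr} and \eqref{cpt}, the paths $\tau\mapsto u_m^\tau\in L^1(\Omega_T)$ are uniformly Lipschitz and lie in one compact set. A subsequence converges uniformly to a continuous path $\tau\mapsto u^\tau$. By \eqref{cpt}, every $u^\tau$ is a SOLA. By \eqref{apart} the path is not constant, so it contains a continuum of distinct solutions.\qed

\subsection{Proof of Theorem \ref{T2}}
Existence follows from \eqref{cpt}. Two approximating sequences can be interlaced, so for uniqueness it suffices to show that $u_m$ converges in $L^1(\Omega_T)$ for every sequence $\mu_m$ as in Definition \ref{sola}.

We use the following elementary fact. Suppose that bounded functions $f_m$ converge weakly to $f=\sum c_i\delta_{y_i}$, with distinct $y_i$, and that $\limsup\|f_m\|_1\le\sum|c_i|$. Then $(f_m)_\pm\rightharpoonup f_\pm$. Restricting these functions to slowly shrinking balls and normalizing, we find for each $N$ bounded probability densities $\rho_{m,i}$, with supports shrinking to $y_i$, such that
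\begin{equation}\label{atoms}
\limsup_{m\to\infty}\Big\|f_m-\sum_{i\le N}c_i\rho_{m,i}\Big\|_1\le\sum_{i>N}|c_i|.
\end{equation}
By \eqref{tv} this applies to $\mu_m$. In view of \eqref{contr}, we may therefore assume that $\mu$ has finitely many atoms and $\mu_m=\sum c_i\rho_{m,i}$.

We show that $u_m(t)$ converges in $L^1(\Omega)$ for every $t\notin\{t_i\}$, by induction over the times $t_i$. Let $s$ be one of them. In what follows, sums run over the atoms with $t_i=s$. Choose $\delta_m\to0$ so that the corresponding $\rho_{m,i}$ are supported in $\{|t-s|<\delta_m\}$.

Let $b_m$ be the solution generated by the earlier atoms only. By the induction hypothesis and \eqref{contr}, $b_m$ converges in $L^1(\Omega)$, uniformly for $t$ near $s$. So $b_m(s+\delta_m)$ has a limit $b\in L^1(\Omega)$. The functions $f_m=(u_m-b_m)(s+\delta_m)$ satisfy $\|f_m\|_1\le\sum|c_i|$. They converge weakly to $\sum c_i\delta_{x_i}$, because by \eqref{cpt} the fluxes are bounded in $L^q(\Omega_T)$ for some $q>1$. Hence, by \eqref{atoms},
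\[
u_m(s+\delta_m)=b+\sum c_i\rho'_{m,i}+o(1)\quad\text{in }L^1(\Omega),
\]
where $\rho'_{m,i}$ are bounded probability densities with supports shrinking to $x_i$.

Given $\ep>0$, replace $b$ by a function $\beta\in C_c^\infty(\Omega\setminus\{x_i\})$ with $\|b-\beta\|_1<\ep$. By Lemma \ref{basic}(2), for all small $h>0$ and large $m$, the solutions starting at time $s+\delta_m$ from $\beta$ and from the individual $c_i\rho'_{m,i}$ have disjoint supports in $\Omega$ up to time $s+h$. Their sum is then a solution, and by \eqref{contr} it is within $\ep+o(1)$ of $u_m$ in $L^1(\Omega)$.

At time $s+h$, the summand starting from $\beta$ converges as $m\to\infty$, by \eqref{contr} and continuity in time. Now fix $i$, and divide the summands with indices $m,m'$ by $c_i$. The quotients solve one equation of the type \eqref{str}. At time $s+\max\{\delta_m,\delta_{m'}\}$ both are probability densities supported in a ball whose radius tends to zero as $m,m'\to\infty$. By Proposition \ref{decay} and \eqref{scal}, their $L^1$ distance at time $s+h$ tends to zero.

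Thus $\limsup_{m,m'\to\infty}\|u_m(t)-u_{m'}(t)\|_1\le2\ep$ for $t=s+h$. By \eqref{contr} this persists until the next time $t_i$. Since $\ep$ and $h$ can be taken arbitrarily small, the induction is complete. Dominated convergence gives convergence in $L^1(\Omega_T)$.\qed

\subsection{Proof of Theorem \ref{T3}}
Let $p\le4$. By \eqref{contr} we may assume that the initial data are bounded and compactly supported. Dividing by the common mass and using \eqref{scal}, we may assume that they are probability densities supported in $B_1$. Proposition \ref{decay} gives (2). If $p>4$, the solutions $u^0,v^0$ of Proposition \ref{two}, shifted in time by $1$, provide the counterexample.\qed

\begin{thebibliography}{99}

\bibitem{BDGO} L. Boccardo, A. Dall'Aglio, T. Gallou\"et and L. Orsina, \emph{Nonlinear parabolic equations with measure data}, J. Funct. Anal. \textbf{147} (1997), 237--258.

\bibitem{BG} L. Boccardo and T. Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. \textbf{87} (1989), 149--169.

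\bibitem{BRVV} V. B\"ogelein, F. Ragnedda, S. Vernier Piro and V. Vespri, \emph{Moser--Nash kernel estimates for degenerate parabolic equations}, J. Funct. Anal. \textbf{272} (2017), 2956--2986.

\bibitem{BPS} S.-S. Byun, J.-T. Park and P. Shin, \emph{Global regularity for degenerate/singular parabolic equations involving measure data}, Calc. Var. Partial Differential Equations \textbf{60} (2021).

\bibitem{CG} N. Clozeau and A. Gloria, \emph{Quantitative nonlinear homogenization: control of oscillations}, arXiv:2104.04263.

\bibitem{Dal} A. Dall'Aglio, \emph{Approximated solutions of equations with $L^1$ data. Application to the $H$-convergence of quasi-linear parabolic equations}, Ann. Mat. Pura Appl. (4) \textbf{170} (1996), 207--240.

\bibitem{DMOP} G. Dal Maso, F. Murat, L. Orsina and A. Prignet, \emph{Renormalized solutions of elliptic equations with general measure data}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{28} (1999), 741--808.

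\bibitem{DiB} E. DiBenedetto, \emph{Degenerate parabolic equations}, Springer, 1993.

\bibitem{DGV} E. DiBenedetto, U. Gianazza and V. Vespri, \emph{Harnack's inequality for degenerate and singular parabolic equations}, Springer, 2012.

\bibitem{DPP} J. Droniou, A. Porretta and A. Prignet, \emph{Parabolic capacity and soft measures for nonlinear equations}, Potential Anal. \textbf{19} (2003), 99--161.

\bibitem{DMV} F. G. D\"uzg\"un, S. Mosconi and V. Vespri, \emph{Harnack and pointwise estimates for degenerate or singular parabolic equations}, arXiv:1901.10594.

\bibitem{KV} S. Kamin and J. L. V\'azquez, \emph{Fundamental solutions and asymptotic behaviour for the $p$-Laplacian equation}, Rev. Mat. Iberoamericana \textbf{4} (1988), 339--354.

\bibitem{KiV} S. Kichenassamy and L. V\'eron, \emph{Singular solutions of the $p$-Laplace equation}, Math. Ann. \textbf{275} (1986), 599--615.

\bibitem{Kil} T. Kilpel\"ainen, \emph{$p$-Laplacian type equations involving measures}, Proceedings of the ICM (Beijing, 2002), arXiv:math/0304392.

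\bibitem{Kuu} T. Kuusi, \emph{Harnack estimates for weak supersolutions to nonlinear degenerate parabolic equations}, Ann. Sc. Norm. Super. Pisa (5) \textbf{7} (2008), 673--716.

\bibitem{KM} T. Kuusi and G. Mingione, \emph{The Wolff gradient bound for degenerate parabolic equations}, J. Eur. Math. Soc. \textbf{16} (2014), 835--892.

\bibitem{Mos} J. Moser, \emph{A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. \textbf{17} (1964), 101--134.

\bibitem{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. (2) \textbf{157} (2003), 715--742.

\bibitem{Ser} J. Serrin, \emph{Pathological solutions of elliptic differential equations}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{18} (1964), 385--387.

\bibitem{Tar} L. Tartar, \emph{The general theory of homogenization}, Springer, 2009.

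\bibitem{Car} \emph{Uniqueness of the fundamental solution for quasilinear equations of $p$-Laplacian type on Carnot groups}, preprint, arXiv:2612.06665.

\bibitem{Whi} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. \textbf{1} (1935), 514--517.

\end{thebibliography}

\end{document}
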